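\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}

\title{In positive characteristic every Lie identity\\ implies a linearized Engel identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Lie algebra of characteristic $p>0$ satisfying a polynomial identity satisfies a linearized Engel identity, of degree bounded in terms of $p$ and the degree of the given identity. This extends Kemer's theorem on associative algebras to all Lie algebras. It follows that such a Lie algebra satisfies a standard identity, and that Higman's commutator congruence for groups of prime power exponent holds, in some degree, in every group with an identity. We also show that if such a Lie algebra is a sum of nilpotent ideals of bounded class, then it is $m$-Engel for some $m$.
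\end{abstract}

\section{Introduction}

Let $L$ be a Lie algebra over a field. Long brackets are left normed, and $L$ is called $n$-Engel if $[y,x,\ldots,x]=0$ for all $x,y\in L$, where $x$ occurs $n$ times. Linearizing in $x$, we obtain the \emph{linearized Engel identity}
$$\sum_{\sigma\in S_n}[y,x_{\sigma(1)},\ldots,x_{\sigma(n)}]\equiv 0. \eqno(E_n)$$
In characteristic zero $E_n$ is equivalent to the $n$-Engel identity. In characteristic $p\leq n$ it is much weaker.

This identity is the link between Burnside-type problems and Lie algebras. Higman \cite{Hi} showed that the Lie algebra over $\mathbb F_p$ associated with a group of exponent $p^k$ satisfies $E_{p^k-1}$. Zelmanov \cite{Z90,Z91} solved the restricted Burnside problem by proving that a finitely generated Lie algebra satisfying some $E_n$ is nilpotent if the commutators in its generators are ad-nilpotent of bounded index.

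For a group with an arbitrary identity less information has been available. Wilson and Zelmanov \cite{WZ} proved that the associated Lie algebra satisfies \emph{some} polynomial identity, and Zelmanov extended his nilpotency theorem to Lie algebras with an arbitrary identity \cite{Z17}. From these two results Shumyatsky, Tortora and Tota \cite{STT} deduced that residually finite Engel groups with an identity are locally nilpotent. This leaves a basic question about the hypothesis on which all such results depend: how much more general is an arbitrary identity than an identity of Engel type? Our main theorem shows that, for Lie algebras of positive characteristic, it is no more general at all.

\begin{thmA}
For every prime $p$ and every $d\geq1$ there is a number $N=N(p,d)$ with the following property. If a Lie algebra over a field of characteristic $p$ satisfies a nontrivial polynomial identity of degree $d$, then it satisfies the linearized Engel identity $E_N$.
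\end{thmA}

No finiteness or nil condition is assumed. The two-dimensional non-abelian Lie algebra shows that the theorem fails in characteristic zero, and that $N$ must depend on $p$.

The closest earlier result is a theorem of Kemer \cite{Ke}, which settled a conjecture of Volichenko: an associative algebra of positive characteristic with a polynomial identity satisfies a symmetric identity $\sum_\sigma x_{\sigma(1)}\cdots x_{\sigma(n)}\equiv0$ and a standard identity. It yields Theorem A when the operators $\ad x$ generate an associative algebra with an identity. That condition fails for many Lie algebras with an identity, such as the free soluble Lie algebras of derived length three. As far as we know, the general case is new. Our proof uses neither Kemer's theorem nor those of Zelmanov.

We give two consequences in Section 3. A Lie algebra of positive characteristic with an identity satisfies a standard identity (Corollary \ref{standard}), and Higman's result extends from the identity $x^{p^k}\equiv1$ to all group identities (Corollary \ref{groups}). Theorem A also shows that, when the indices of ad-nilpotency are bounded, the positive characteristic case of the theorem in \cite{Z17} already follows from the original theorem in \cite{Z90,Z91}.

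A further application produces a genuine Engel identity, whose degree does not depend on the number of generators.

\begin{thmB}
Let $L$ be a Lie algebra over a field of characteristic $p>0$ satisfying a nontrivial identity of degree $d$. Suppose that $L$ is a sum of ideals, each nilpotent of class at most $k$. Then $L$ is $m$-Engel for some $m$ depending only on $p$, $d$ and $k$.
\end{thmB}

The proof of Theorem A is an induction on the degree of a polynomial that vanishes on generalized eigenvectors with independent eigenvalues. Encoding linearized identities by commuting variables of square zero is a standard device, used extensively by Zelmanov. Separating the terms of an identity by means of $p$-th powers of a derivation is in the spirit of Kharchenko's work on differential identities \cite{Kh}. The new ingredient is the passage from Lemma \ref{weightzero} to Lemma \ref{power}.

We do not obtain an explicit value of $N(p,d)$. Our results on groups concern their associated Lie algebras, and we do not settle the analogue of the theorem of \cite{STT} for left Engel elements.

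\section{About linearizations and eigenvalues}

This section contains the tools needed later. We write $\ad x$ for the map $y\mapsto[x,y]$. Thus $E_n$ says that $\sum_{\sigma\in S_n}\ad x_{\sigma(1)}\cdots\ad x_{\sigma(n)}=0$, and in particular $E_n$ implies $E_{n+1}$. The following formulas are classical (cf.\ \cite[Chapter V]{Ja}).

\begin{lem}\label{jac}
Let $B$ be an associative algebra of characteristic $p$ and let $q$ be a power of $p$.
\begin{itemize}
\item[$(i)$] If $u,v\in B$ and $e$ is a central element with $e^2=0$, then
$$(u+ev)^q=u^q+e\,(\ad u)^{q-1}(v).$$
\item[$(ii)$] For $x_1,\ldots,x_q\in B$ we have
$$\sum_{\sigma\in S_q}x_{\sigma(1)}\cdots x_{\sigma(q)}=\sum_{\tau}\ad x_{\tau(2)}\cdots\ad x_{\tau(q)}(x_1),$$
where $\tau$ runs over the permutations of $\{2,\ldots,q\}$.
\end{itemize}
\end{lem}

\begin{proof}
In characteristic $p$ we have $(X-Y)^{q-1}=\sum_{i=0}^{q-1}X^iY^{q-1-i}$. Taking for $X$ and $Y$ the left and right multiplications by $u$, we get
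$$\sum_{i=0}^{q-1}u^ivu^{q-1-i}=(\ad u)^{q-1}(v).$$
This proves $(i)$, and its linearization in $u$ is $(ii)$.
\end{proof}

For the rest of this section, $K$ is an algebraically closed field of characteristic $p$ and $\V$ is a variety of Lie algebras over $K$. Since $K$ is infinite, the multihomogeneous components of an identity of a variety are again identities, and every variety is closed under tensoring with commutative associative $K$-algebras.

Let $A$ be the free algebra of countable rank in $\V$. Let $C$ be the commutative associative algebra, without unit, on generators $e_1,e_2,\ldots$ subject to $e_i^2=0$. We denote by $\W$ the variety generated by $A\otimes C$.

\begin{lem}\label{lin}
A multihomogeneous Lie polynomial is an identity of $\W$ if and only if its complete linearization is an identity of $\V$. In particular, if $g$ is homogeneous in a variable $z$ and the linearization of $g$ in $z$ is an identity of $\W$, then $g$ is an identity of $\W$.
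\end{lem}

\begin{proof}
Let $g(z_1,\ldots,z_r)$ have degree $d_j$ in $z_j$, and let $\tilde g$ be its complete linearization. Substitute $z_j=\sum_{i=1}^{d_j}a_{ji}\otimes e_{ji}$, where $a_{ji}\in A$ and the $e_{ji}$ are distinct generators of $C$. The result is $\tilde g(a_{ji})\otimes\prod e_{ji}$. So $\tilde g$ vanishes on $A$ if $g$ vanishes on $A\otimes C$.

Conversely, every element of $A\otimes C$ is a finite sum of elements $a\otimes\pi$, where $\pi$ is a nonempty monomial in the $e_i$. Substitute such sums in $g$ and expand. A term in which some summand is used twice is zero, because $\pi^2=0$. The other terms add up to a sum of elements of the form $\tilde g(a_{ji})\otimes\pi'$. This proves the first assertion.

The second follows by applying the first to each multihomogeneous component of $g$, since a polynomial and its linearization in $z$ have the same complete linearization.
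\end{proof}

By a \emph{pair} $(L,c)$ we mean an algebra $L\in\W$ together with an element $c\in L$ such that $\ad c$ is locally finite. Then $L=\bigoplus_{\lambda\in K}L_\lambda$, where $L_\lambda$ is the generalized eigenspace of $\ad c$ for $\lambda$, and $[L_\lambda,L_\mu]\subseteq L_{\lambda+\mu}$.

Consider Lie polynomials $g$ in the variables $c,y_1,\ldots,y_n$ that are linear in each $y_i$. They form a module over $K[t_1,\ldots,t_n]$, where $t_i$ acts by substituting $[c,y_i]$ for $y_i$. In any pair, $g$ defines a linear map $L^{\otimes n}\to L$. For a polynomial $P$, the map defined by $Pg$ is $g\circ P(T_1,\ldots,T_n)$, where $T_i$ is $\ad c$ acting on the $i$-th factor.

Given $\lambda=(\lambda_1,\ldots,\lambda_n)\in K^n$, we say that $g$ \emph{vanishes at} $\lambda$ if, in every pair, $g$ is zero on
$$Y_\lambda=L_{\lambda_1}\otimes\cdots\otimes L_{\lambda_n}.$$
The operator $P(T_1,\ldots,T_n)-P(\lambda)$ is locally nilpotent on $Y_\lambda$. Hence the polynomials vanishing at $\lambda$ form a submodule, and
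\begin{equation}\label{cancel}
\text{if $Pg$ vanishes at $\lambda$ and $P(\lambda)\neq0$, then $g$ vanishes at $\lambda$.}
\end{equation}

\begin{lem}\label{krull}
If $g$ vanishes at $\lambda$, then there is a polynomial $P$ with $P(\lambda)\neq0$ such that $Pg$ is an identity of $\W$.
\end{lem}

\begin{proof}
Let $F$ be the free algebra of $\W$ on $c,y_1,\ldots,y_n$, and let $M$ be its component of degree one in each $y_i$. Since $\ad c$ is a derivation, the $K[t_1,\ldots,t_n]$-module $M$ is generated by the finitely many multilinear monomials in $y_1,\ldots,y_n$.

For $k\geq1$, let $I_k$ be the ideal of $F$ generated by the elements $(\ad c-\lambda_i)^ky_i$. The derivation $\ad c$ is locally finite on the generators of $F/I_k$, and so on all of $F/I_k$. Thus $(F/I_k,c)$ is a pair, in which the image of $y_i$ belongs to the generalized eigenspace for $\lambda_i$. It follows that the image of $g$ in $M$ lies in
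$$M\cap I_k=\sum_{i}(t_i-\lambda_i)^kM\subseteq\mathfrak m^kM,$$
where $\mathfrak m=(t_1-\lambda_1,\ldots,t_n-\lambda_n)$. This holds for every $k$. By Krull's intersection theorem, the image of $g$ is annihilated by an element of $1+\mathfrak m$.
\end{proof}

We call $\lambda\in K^n$ \emph{generic} if $\lambda_1,\ldots,\lambda_n$ are linearly independent over $\mathbb F_p$. Equivalently, $\Delta_n(\lambda)\neq0$, where $\Delta_n$ is the product of all nonzero linear forms in $n$ variables with coefficients in $\mathbb F_p$. We say that $g$ is \emph{generically zero} if it vanishes at every generic $\lambda$.

\begin{cor}\label{null}
If $g$ is generically zero, then $\Delta_n^m g$ is an identity of $\W$ for some $m\geq1$.
\end{cor}

\begin{proof}
By Lemma \ref{krull}, every common zero of the annihilator of $g$ in $M$ is a zero of $\Delta_n$. Now apply Hilbert's Nullstellensatz.
\end{proof}

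Finally, we recall Moore's determinant \cite{Mo}: $\det\big(\lambda_j^{p^{i-1}}\big)_{1\leq i,j\leq n}$ is nonzero if and only if $\lambda$ is generic.

\section{Proof of Theorem A}

We keep the notation of Section 2. Let $n\geq1$, and let $f(x,y_1,\ldots,y_n)$ be a multilinear Lie polynomial not involving $c$. In each monomial of $f$ the variable $x$ is bracketed with a monomial in the $y_j$. Expanding this bracket by the Leibniz rule, we can write
\begin{equation}\label{fj}
f(x,y_1,\ldots,y_n)=\sum_{j=1}^n f_j(y_1,\ldots,[x,y_j],\ldots,y_n),
\end{equation}
where each $f_j$ is a multilinear Lie polynomial of degree $n$. If $U$ is a linear operator on a Lie algebra, we put
$$f^{U}(y)=\sum_{j=1}^n f_j(y_1,\ldots,Uy_j,\ldots,y_n),\qquad y=(y_1,\ldots,y_n).$$
This expression is linear in $U$, and $f^{\ad x}(y)=f(x,y)$.

In the next three lemmas we assume that $f$ is generically zero as a polynomial in its $n+1$ variables, and we fix a generic $\lambda\in K^n$.

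\begin{lem}\label{one}
For all sufficiently large powers $q$ of $p$ the following holds. If $(L,c)$ is a pair, $h\in L_0$ and $y_j\in L_{\lambda_j}$, then
$$f\big((\ad c)^{q-1}h,\,y_1,\ldots,y_n\big)=0.$$
\end{lem}

\begin{proof}
Let $t_0$ be the indeterminate acting on the variable $x$. By Corollary \ref{null}, $\Delta_{n+1}^mf$ is an identity of $\W$ for some $m$. Write $\Delta_{n+1}=t_0^{p-1}Q$. Up to sign, $Q$ is the product of the linear forms over $\mathbb F_p$ that involve at least one of $t_1,\ldots,t_n$, so $Q(0,\lambda)\neq0$. By \eqref{cancel}, the polynomial $t_0^{m(p-1)}f$ vanishes at $(0,\lambda)$. Hence any $q$ with $q-1\geq m(p-1)$ will do.
\end{proof}

Let $q$ be as in Lemma \ref{one}, and define multilinear Lie polynomials
$$g_0(x_1,\ldots,x_q,y)=f^{\ad x_1\cdots\ad x_q}(y),\qquad
g=\sum_{\sigma\in S_q}g_0(x_{\sigma(1)},\ldots,x_{\sigma(q)},y).$$

\begin{lem}\label{weightzero}
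The polynomial $g$ vanishes at $(0,\ldots,0,\lambda)\in K^{q+n}$.
\end{lem}

\begin{proof}
Let $(L,c)$ be a pair, and take $x_1,\ldots,x_q\in L_0$ and $y_j\in L_{\lambda_j}$. Let $R=K[e_1,\ldots,e_q]/(e_1^2,\ldots,e_q^2)$. The algebra $\tilde L=L\otimes R$ belongs to $\W$. Put
$$c_i=c+e_1x_1+\cdots+e_ix_i\in\tilde L\qquad(0\leq i\leq q).$$
Since the $x_j$ lie in $L_0$, the operator $\ad c_i$ preserves each subspace $L_\mu\otimes R$. It is congruent to $\ad c$ modulo the maximal ideal of $R$, which is nilpotent, so $\ad c_i-\mu$ is locally nilpotent on $L_\mu\otimes R$. Therefore $(\tilde L,c_i)$ is a pair, and its generalized eigenspaces are the subspaces $L_\mu\otimes R$.

By Lemma \ref{jac}$(i)$, for $1\leq i\leq q$ we have
$$(\ad c_i)^q-(\ad c_{i-1})^q=\ad h_i,\qquad\text{where } h_i=(\ad c_{i-1})^{q-1}(e_ix_i).$$
Lemma \ref{one}, applied to the pair $(\tilde L,c_{i-1})$, gives $f^{\ad h_i}(y)=f(h_i,y)=0$. Summing over $i$, we obtain $f^U(y)=0$ for
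$$U=(\ad c+e_1\ad x_1+\cdots+e_q\ad x_q)^q-(\ad c)^q.$$
The coefficient of $e_1\cdots e_q$ in $U$ is $\sum_{\sigma}\ad x_{\sigma(1)}\cdots\ad x_{\sigma(q)}$. Hence the coefficient of $e_1\cdots e_q$ in $f^U(y)$ is $g(x_1,\ldots,x_q,y)$, and it is zero.
\end{proof}

The element $c$ itself lies in $L_0$. Substituting it for all the $x_i$ in $g$ gives no information, because the result is divisible by $q!$. The variety $\W$ was chosen so that this factor can be removed.

\begin{lem}\label{power}
The polynomial $\sum_{j=1}^n t_j^qf_j$ vanishes at $\lambda$.
\end{lem}

\begin{proof}
Let $s_1,\ldots,s_q$ be the indeterminates acting on $x_1,\ldots,x_q$. By Lemmas \ref{weightzero} and \ref{krull}, there is a polynomial $P(s,t)$ with $P(0,\lambda)\neq0$ such that $Pg$ is an identity of $\W$. Replace $P$ by the product of its $q!$ images under the permutations of $s_1,\ldots,s_q$. Both properties are preserved, and $P$ is now symmetric in the $s_i$.

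Let $z$ be a new variable, and consider the Lie polynomial
$$\Theta(c,z,y)=(Pg_0)(z,\ldots,z,y).$$
It is homogeneous of degree $q$ in $z$. Its linearization in $z$ is
$$\sum_{\sigma\in S_q}(Pg_0)(x_{\sigma(1)},\ldots,x_{\sigma(q)},y),$$
and this equals $Pg$ because $P$ is symmetric in the $s_i$. By Lemma \ref{lin}, $\Theta$ is an identity of $\W$.

Now put $z=c$. Since $[c,c]=0$, the monomials of $P$ that involve some $s_i$ contribute nothing. Moreover,
$$g_0(c,\ldots,c,y)=f^{(\ad c)^q}(y)=\sum_{j=1}^n t_j^qf_j.$$
Thus $P(0,t)\sum_jt_j^qf_j$ is an identity of $\W$. As $P(0,\lambda)\neq0$, the lemma follows from \eqref{cancel}.
\end{proof}

We can now lower the degree.

\begin{pro}\label{drop}
If $f$ is generically zero, then the polynomials $f_1,\ldots,f_n$ in \eqref{fj} are generically zero.
\end{pro}

\begin{proof}
Let $\lambda\in K^n$ be generic and let $q$ be a sufficiently large power of $p$. By Lemma \ref{power}, the $n$ polynomials
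$$\sum_{j=1}^n t_j^{\,qp^{i-1}}f_j\qquad(1\leq i\leq n)$$
vanish at $\lambda$. Let $D$ be the determinant of the matrix $\big(t_j^{\,qp^{i-1}}\big)$. Multiplying by the adjugate matrix, we see that each $Df_j$ vanishes at $\lambda$. But $D(\lambda)$ is the $q$-th power of the Moore determinant of $\lambda$, so it is nonzero. By \eqref{cancel}, each $f_j$ vanishes at $\lambda$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem A}]
Let $L$ be a Lie algebra of characteristic $p$ with a nontrivial identity of degree $d$. By the usual linearization process, $L$ satisfies a nontrivial multilinear identity of degree at most $d$. Multilinear identities survive extension of scalars, so we may assume that the ground field $K$ is algebraically closed. Let $\V$ be the variety defined by this multilinear identity, and let $\W$ be as in Section 2.

By Lemma \ref{lin}, the same identity holds in $\W$. In particular, there is a multilinear polynomial which is nonzero in the free Lie algebra and is generically zero. Choose such a polynomial $f$ of least degree. If its degree were at least two, then one of the $f_j$ in \eqref{fj} would be nonzero in the free Lie algebra. It would be generically zero by Proposition \ref{drop}, contrary to the choice of $f$.

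Therefore the polynomial $y_1$ is generically zero. Since $\Delta_1=\pm t_1^{p-1}$, Corollary \ref{null} shows that $(\ad c)^Ny_1$ is an identity of $\W$ for some $N$. By Lemma \ref{lin}, its complete linearization is an identity of $\V$. Thus $L$ satisfies $E_N$.

It remains to see that $N$ can be bounded in terms of $p$ and $d$. Otherwise, for every $i$ there is a Lie algebra $L^{(i)}$, over a field $K_i$ of characteristic $p$, which satisfies a nontrivial multilinear identity of degree at most $d$ but does not satisfy $E_i$. A nonprincipal ultraproduct of the $L^{(i)}$ is a Lie algebra over the corresponding ultraproduct of the $K_i$. It satisfies a nontrivial multilinear identity of degree at most $d$, and it satisfies no $E_N$. This contradicts what we have just proved.
\end{proof}

The second half of Kemer's theorem also carries over to Lie algebras.

\begin{cor}\label{standard}
Let $L$ be a Lie algebra of characteristic $p$ with a nontrivial identity of degree $d$, and let $N=N(p,d)$. Then $L$ satisfies the standard identity
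$$\sum_{\sigma\in S_{2N}}\sgn(\sigma)\,[y,x_{\sigma(1)},\ldots,x_{\sigma(2N)}]\equiv0.$$
\end{cor}

\begin{proof}
Group the permutations $\sigma$ according to the partition of $\{1,\ldots,2N\}$ into the pairs $\{\sigma(2i-1),\sigma(2i)\}$. Interchanging the two members of a pair changes the sign, while permuting the pairs does not. So the terms belonging to a partition $\{a_1,b_1\},\ldots,\{a_N,b_N\}$ add up to
$$\pm\sum_{\tau\in S_N}[y,u_{\tau(1)},\ldots,u_{\tau(N)}],\qquad\text{where } u_i=[x_{a_i},x_{b_i}].$$
This sum is zero by Theorem A.
\end{proof}

For a group $G$, let $D_i(G)=\prod_{jp^k\geq i}\gamma_j(G)^{p^k}$ be the $i$-th term of the Zassenhaus series, and let $L_p(G)=\bigoplus_i D_i(G)/D_{i+1}(G)$ be the associated Lie algebra over $\mathbb F_p$. By \cite[Theorem 1]{WZ}, if $G$ satisfies a nontrivial group identity, then $L_p(G)$ satisfies a nontrivial polynomial identity.

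\begin{cor}\label{groups}
For every nontrivial group word $w$ and every prime $p$ there is a number $N$ such that $L_p(G)$ satisfies $E_N$ for all groups $G$ with the identity $w\equiv1$. In other words, if $g\in D_{i_0}(G)$ and $x_j\in D_{i_j}(G)$ for $1\leq j\leq N$, then
$$\prod_{\sigma\in S_N}[g,x_{\sigma(1)},\ldots,x_{\sigma(N)}]\in D_{i_0+i_1+\cdots+i_N+1}(G).$$
\end{cor}

\begin{proof}
Let $\Gamma$ be the free group of countable rank in the variety defined by $w$. By \cite[Theorem 1]{WZ} and Theorem A, $L_p(\Gamma)$ satisfies $E_N$ for some $N$. Any given $g,x_1,\ldots,x_N$ lie in the corresponding terms of the Zassenhaus series of some finitely generated subgroup $H$ of $G$. Since $H$ is a quotient of $\Gamma$, the algebra $L_p(H)$ is a quotient of $L_p(\Gamma)$. Hence the congruence holds in $H$, and so in $G$.
\end{proof}

\section{Proof of Theorem B}

Let $L$ be as in Theorem B. Denote by $\mathfrak g$ the smallest Lie subalgebra of $\operatorname{End}(L)$ that contains $\ad L$ and is closed under taking $p$-th powers. Since $[u^p,v]=(\ad u)^p(v)$, we have $[\mathfrak g,\mathfrak g]\subseteq\ad L$. Take a nontrivial multilinear identity of $L$ of degree at most $d$, and replace each variable by a bracket of two new variables. This gives a nontrivial identity of $\mathfrak g$ of degree at most $2d$. By Theorem A, there is a power $q$ of $p$, depending only on $p$ and $d$, such that $\mathfrak g$ satisfies $E_{q-1}$.

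An ideal of $\mathfrak g$ is \emph{restricted} if it is closed under $p$-th powers. We say that it has \emph{index at most} $r$ if every product of $r$ of its elements in $\operatorname{End}(L)$ is zero. Let $\mathfrak g_r$ be the sum of all restricted ideals of index at most $r$. Clearly $\mathfrak g_1=0$.

\begin{lem}\label{index}
If $r\geq2$ and $a\in\mathfrak g_r$, then $a^q\in\mathfrak g_{r-1}$.
\end{lem}

\begin{proof}
Write $a=x_1+\cdots+x_l$, where $x_i$ belongs to a restricted ideal $\mathfrak a_i$ of index at most $r$. Let $\mathfrak b_i$ be the span of $[\mathfrak a_i,\mathfrak a_i]$ and the $p$-th powers of the elements of $\mathfrak a_i$. This is a restricted ideal of $\mathfrak g$. Its elements are sums of products of at least two elements of $\mathfrak a_i$, so its index is at most $\lceil r/2\rceil\leq r-1$. It is therefore enough to show that $a^q\in\sum_i\mathfrak b_i$.

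In the free associative algebra on $X_1,\ldots,X_l$, the element $(X_1+\cdots+X_l)^q$ belongs to the restricted Lie subalgebra generated by the $X_i$. By Jacobson's formula \cite[Chapter V]{Ja}, this subalgebra is spanned by the elements $\rho^{p^j}$, where $\rho$ is a Lie monomial and $j\geq0$. These elements are multihomogeneous. We examine the multihomogeneous components of $(X_1+\cdots+X_l)^q$ at $X_i=x_i$.

First take a component of degree at least two in some $X_i$. It is a linear combination of elements $\rho^{p^j}$ in which $\rho$ involves $X_i$, and involves it at least twice if $j=0$. The value of such an element lies in $\mathfrak b_i$.

Every other component is the sum of the products, in all possible orders, of $q$ distinct variables. By Lemma \ref{jac}$(ii)$, its value is a value in $\mathfrak g$ of the left-hand side of $E_{q-1}$, up to sign. Hence it is zero.
\end{proof}

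\begin{proof}[{\bf Proof of Theorem B}]
Let $I$ be an ideal of $L$ that is nilpotent of class at most $k$. Any product of $k+1$ elements of $\ad I$ is zero on $L$. The subspace $\ad I$ is an ideal of $\mathfrak g$, so the restricted subalgebra it generates is a restricted ideal of $\mathfrak g$ of index at most $k+1$. Since $L$ is a sum of such ideals $I$, we have $\ad L\subseteq\mathfrak g_{k+1}$.

Applying Lemma \ref{index} $k$ times, we get $(\ad x)^{q^k}\in\mathfrak g_1=0$ for every $x\in L$. Thus $L$ is $q^k$-Engel.
\end{proof}

\begin{thebibliography}{10}

\bibitem{Hi} G. Higman, \textit{Lie ring methods in the theory of finite nilpotent groups}, Proc. Internat. Congress Math. (Edinburgh, 1958), Cambridge University Press, 1960, 307--312.

\bibitem{Ja} N. Jacobson, \textit{Lie algebras}, Interscience, New York, 1962.

\bibitem{Ke} A.\,R. Kemer, \textit{The standard identity in characteristic $p$: a conjecture of I.\,B. Volichenko}, Israel J. Math. {\bf 81} (1993), 343--355.

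\bibitem{Kh} V.\,K. Kharchenko, \textit{Differential identities of prime rings}, Algebra and Logic {\bf 17} (1978), 155--168.

\bibitem{Mo} E.\,H. Moore, \textit{A two-fold generalization of Fermat's theorem}, Bull. Amer. Math. Soc. {\bf 2} (1896), 189--199.

\bibitem{STT} P. Shumyatsky, A. Tortora and M. Tota, \textit{Engel groups with an identity}, arXiv preprint, May 2018.

\bibitem{WZ} J.\,S. Wilson and E.\,I. Zelmanov, \textit{Identities for Lie algebras of pro-$p$ groups}, J. Pure Appl. Algebra {\bf 81} (1992), 103--109.

\bibitem{Z90} E.\,I. Zelmanov, \textit{Solution of the restricted Burnside problem for groups of odd exponent}, Math. USSR Izv. {\bf 36} (1991), 41--60.

\bibitem{Z91} E.\,I. Zelmanov, \textit{A solution of the restricted Burnside problem for $2$-groups}, Math. USSR Sb. {\bf 72} (1992), 543--565.

\bibitem{Z17} E.\,I. Zelmanov, \textit{Lie algebras and torsion groups with identity}, J. Comb. Algebra {\bf 1} (2017), 289--340.

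\end{thebibliography}
\end{document}
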